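\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\newcommand{\Rbb}{\mathbb R}
\newcommand{\eps}{\epsilon}
\newcommand{\vs}{\varsigma}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cM}{\mathcal M}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\bA}{\mathbf A}
\newcommand{\bF}{\mathbf F}
\newcommand{\bH}{\mathbf H}
\allowdisplaybreaks

\begin{document}

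\title[Black holes from small perturbations of an expanding universe]{Black holes from arbitrarily small perturbations of an expanding universe: The nonlinear Jeans instability for the Einstein--Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Einstein--Euler equations for a barotropic gas whose pressure behaves like $\rho^\gamma$, $\gamma>4/3$, at low density. We prove that black holes form from perturbations of the flat expanding FLRW solution that are arbitrarily small in $C^\infty$ and supported in a fixed ball. The mass of the black hole can be any number above a constant determined by the gas and the initial density. The solution is smooth for all time on and outside the event horizon, it is exactly FLRW far from the hole, and its density blows up at a spacelike singularity inside. The perturbations that we construct collapse at time $\varepsilon^{-3/2+o(1)}$, where $\varepsilon$ is their size; this is the time scale of the linear Jeans instability. The same holds on every sufficiently large flat torus, where the FLRW solution is known to be stable for $1<\gamma<4/3$.
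\end{abstract}

\maketitle

\section{Introduction}

The gravitational instability of a uniform gas is the accepted explanation of why the universe has structure. Jeans \cite{Jeans} found it in the linearized Newtonian equations. Lifshitz \cite{Lifshitz} and Bonnor \cite{Bonnor} showed that, in a matter dominated expanding universe, the density contrast of a long wave grows like $t^{2/3}$. Linear theory cannot tell where this growth ends. The pressure rises as the gas is compressed. It may halt the collapse, or it may produce shocks that end the classical solution first. Liu \cite{Liu} proved that the density contrast blows up in a scalar model of the nonlinear problem. The question behind that work is whether a small disturbance of an expanding universe with pressure can collapse completely under the actual equations of a self-gravitating fluid.

We answer this question for the Einstein--Euler equations
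\begin{equation}\label{e:EE}
\mathrm{Ric}-\tfrac12\,\mathrm{Scal}\,g=8\pi\bigl((\rho+p)\,u\otimes u+p\,g\bigr),\qquad g(u,u)=-1,\qquad p=p(\rho).
\end{equation}
The pressure law is smooth on $(0,\infty)$, and its sound speed $c=(dp/d\rho)^{1/2}$ satisfies $0<c\le1$. We assume that for some $\gamma>4/3$,
\begin{equation}\label{e:eos}
c^2\ge C^{-1}\rho^{\gamma-1},\qquad \Bigl|\frac{d^jp}{d\rho^j}\Bigr|\le C_j\rho^{\gamma-j}\qquad(0<\rho\le1,\ j\ge0).
\end{equation}
The inverse specific enthalpy $N$ and the rest mass density $n$ are
\begin{equation}\label{e:Nn}
N(\rho)=\exp\Bigl(-\int_0^\rho\frac{dp}{\rho+p}\Bigr),\qquad n(\rho)=(\rho+p)N,\qquad\text{so that}\quad \frac{dn}{d\rho}=N .
\end{equation}
Examples are the degenerate Fermi gas and the polytropes $p=Cn^\gamma$, $\rho=n+p/(\gamma-1)$, with $4/3<\gamma\le2$. The monatomic gas $\gamma=5/3$ is among them.

Keeping the pressure law, the initial time and the support of the perturbation fixed, we prove three things.

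(1) There are perturbations of the flat Friedmann--Lema\^itre--Robertson--Walker (FLRW) solution, tending to zero with all their derivatives, that form trapped surfaces and then reach infinite density in finite time.

(2) The singularity lies inside a black hole of prescribed mass. No shock or other singularity ever forms on or outside its event horizon.

(3) The time of collapse is the one suggested by the linear growth rate $t^{2/3}$.

The \emph{basic idea} is to follow a dust solution in which all shells leave the big bang together and the shell labeled $x$ recollapses at a time $t_c(x)$. We let $t_c$ be a large constant $T$ in a core and let it tend to infinity at a finite value of $x$. The pressure is not small relative to the initial perturbation, which tends to zero as $T\to\infty$. Moreover the dust solution is unstable to the past near the big bang and to the future near its collapse. We therefore do not start from the initial slice. We construct an approximate solution of high order by solving two-point problems along the shells. We then solve the exact equations in both time directions, starting from the hypersurface on which the shells turn around.

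\subsection{Main theorems}\label{s:main}
For $L\ge1$ put $\kappa=L^{2-2\gamma}$ and $p_\kappa(\rho)=L^2p(L^{-2}\rho)$. If $(g,\rho)$ solves \eqref{e:EE} with pressure $p_\kappa$, then $(L^2g,L^{-2}\rho)$ solves it with pressure $p$. Thus small $\kappa$ corresponds to large mass for one fixed gas. For the law $p_\kappa$, with $N$ and $n$ defined accordingly, we write the flat expanding FLRW solution as
\begin{equation}\label{e:flrw}
\bar g=-N(\bar\rho)^2dt^2+(6\pi\bar n)^{-2/3}d\mathbf x^2,\qquad \bar\rho(1)=\frac1{6\pi}.
\end{equation}
We put $x=|\mathbf x|$. The comoving ball of radius $x$ has rest mass $\frac29x^3$.

We next define the reference solution. Let $A(s)$, $0<s<1$, be the cycloid
\begin{equation}\label{e:cycloid}
A=\frac{1-\cos\xi}{(18\pi^2)^{1/3}},\qquad s=\frac{\xi-\sin\xi}{2\pi},\qquad\text{which solves}\quad A_{ss}=-\frac2{9A^2}.
\end{equation}
Fix a smooth nondecreasing function $\theta$ on $[0,9)$ that vanishes on $[0,8]$ and equals $\exp(1/(9-x))$ near $9$. Set $\theta=\infty$ on $[9,\infty)$. For $T$ large define
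\begin{equation}\label{e:dust}
\begin{gathered}
t_c=T+\theta(x),\qquad s=\frac t{t_c},\qquad \tau=t(1-s),\qquad \Lambda=\min\{t,\,t_c-t+\theta\},\\
a=t_c^{2/3}A(s),\qquad Q=1+\frac{x\,\partial_xa}{a},\qquad \rho_d=\frac1{6\pi a^3Q}.
\end{gathered}
\end{equation}
For $x\ge9$ this means $s=0$, $\tau=\Lambda=t$ and $a=t^{2/3}$. The shells with area radius $xa$, mass $\frac29x^3$ and density $\rho_d$ form a Lema\^itre--Tolman--Bondi dust solution.

Our solutions have the form
\begin{equation}\label{e:metric}
g=-N(\rho)^2dt^2+b^2dx^2+R^2d\Omega^2,\qquad u=N^{-1}\partial_t .
\end{equation}
A dot denotes $\partial_t$ and a prime denotes $\partial_x$. We set $U=\dot R/N$ and $\Gamma=R'/b$, and we define the Hawking mass $m$ by $\Gamma^2=1+U^2-2m/R$. The first theorem says that the dust solution survives the addition of pressure, uniformly in $T$.

\begin{theorem}\label{t:1}
Assume \eqref{e:eos}. There are $\kappa_0,\delta,T_0>0$ such that for $\kappa\le\kappa_0$ and $T\ge T_0$, equation \eqref{e:EE} with pressure $p_\kappa$ has a smooth solution \eqref{e:metric} on $\{(t,\mathbf x):1\le t\le t_c(x)-1\}$ with the following properties. All constants are independent of $\kappa$ and $T$.
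\begin{enumerate}
\item For $x\ge19/2$ it equals \eqref{e:flrw}. For $x\le7$ it is a closed FLRW solution, with $R=x\,\mathsf a(t)$, $\Gamma^2=1-\mathsf kx^2$ and $C^{-1}T^{-2/3}\le\mathsf k\le CT^{-2/3}$.
\item For $0<x\le10$,
\begin{multline}\label{e:main}
\Bigl|\log\frac R{xa}\Bigr|+\Bigl|\log\frac{R'}{aQ}\Bigr|+\Bigl|\log\frac{9m}{2x^3}\Bigr|+\Bigl|\log\frac\rho{\rho_d}\Bigr|+\tau^{1/3}\Bigl|\frac Ux-\dot a\Bigr|\\
+\tau\Bigl|\partial_t\log\frac b{aQ}\Bigr|+|1-N|+\frac{|N'|}b\le C\kappa\Lambda^{-\delta}.
\end{multline}
\item For all $j\ge0$ and $\eps>0$, its Cauchy data on $t=1$ differ from those of \eqref{e:flrw} by at most $C_{j,\eps}T^{-2/3+\eps}$ in $C^j(\Rbb^3)$.
\end{enumerate}
\end{theorem}

The second theorem is our main result. It concerns the original, unscaled gas.

\begin{theorem}\label{t:2}
Assume \eqref{e:eos}. Let $\bar{\mathcal D}$ be the Cauchy data of the flat expanding FLRW solution on any homogeneous slice $\Sigma_0\cong\Rbb^3$. There is $M_0>0$ with the following property. Let $B\subset\Sigma_0$ be an open ball of rest mass $M\ge M_0$, and let $B'$ be the concentric ball with $10/9$ times its radius. For every large $T$ there are smooth spherically symmetric data $\mathcal D_T$, satisfying the constraints and equal to $\bar{\mathcal D}$ outside $B'$, such that
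\begin{equation}\label{e:size}
C^{-1}T^{-2/3}\le\|\mathcal D_T-\bar{\mathcal D}\|_{C^j}\le C_{j,\eps}T^{-2/3+\eps}\qquad(j\ge2,\ \eps>0),
\end{equation}
with constants independent of $T$. Their maximal future development $\cM$ has these properties.
\begin{enumerate}
\item The fluid lines starting outside $B'$ fill a region $\cF$ that is isometric to the corresponding region of the FLRW solution, for all future time.
\item The black hole region $\mathcal B=\cM\setminus J^-(\cF)$ contains trapped spheres and does not meet $\Sigma_0$. Its boundary $\cH$ is an outgoing null cone with future complete generators. Along $\cH$ the area radius tends to $2M$ and the Hawking mass tends to $M$.
\item There is no singularity on or outside $\cH$: for each $S$, the points of $\overline{J^-(\cF)}\setminus\cF$ at time separation at most $S$ from $\Sigma_0$ form a relatively compact subset of $\cM$. The fluid lines starting in $B$ enter $\mathcal B$. All other fluid lines have infinite length and avoid $\mathcal B$.
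\item The fluid lines starting in the concentric ball of rest mass $M/27$ end at a spacelike singularity, at a common proper time $T_*=(1+o(1))T$. In terms of their proper time $\mathsf t$,
\[
\frac{1-o(1)}{24\pi}\le (T_*-\mathsf t)^2\rho\le\frac{1+o(1)}{6\pi}\qquad\text{as }\mathsf t\to T_* .
\]
\end{enumerate}
\end{theorem}

The region $\cF$ contains a full neighborhood of the future null infinity of the FLRW solution. Hence $\mathcal B$ is a black hole in the usual sense.

\begin{corollary}\label{c:1}
Consider a quotient of the FLRW solution whose initial slice is a flat torus. Suppose that it contains finitely many disjoint embedded closed balls $\overline{B_i'}$, where $B_i$ has rest mass $M_i\ge M_0$.
\begin{enumerate}
\item Theorem \ref{t:2} holds in all these balls simultaneously, with independent collapse times.
\item Every $C^\infty$ neighborhood of the FLRW data contains a nonempty open set of solutions of the constraints, with no symmetry imposed, whose maximal developments contain a trapped surface and are future null geodesically incomplete.
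\end{enumerate}
\end{corollary}

\begin{remark}[The exponent $4/3$]
For $p=C\rho^\gamma$ with $1<\gamma<4/3$, Bernhardt, Fajman and Wyatt \cite{BFW} proved that small perturbations on a torus are future complete and homogenize. So Corollary \ref{c:1} fails in that range. Conversely, parts (1)--(3) of Theorem \ref{t:2} and the corollary's part (2) involve only densities up to slightly above the initial one. They therefore apply to $p=C\rho^\gamma$ with $\gamma>4/3$ whenever $c<1$ initially, as one sees by changing the law at higher densities.
\end{remark}

\begin{remark}[Relation with the reduced model]
For $x\le8$ the function $f=t^2/a^3-1$ solves
\[
\ddot f+\frac4{3t}\dot f-\frac2{3t^2}f(1+f)-\frac43\frac{\dot f^2}{1+f}=0 .
\]
This is the reference equation of \cite{Liu} with its physical coefficients. By \eqref{e:main} and \eqref{e:barphi} below, $\rho/\bar\rho=(1+f)(1+O(\kappa\tau^{-\delta}))$ in the core. Thus this equation governs the Einstein--Euler solution from the linear regime until after trapped surfaces have formed.
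\end{remark}

\begin{remark}
The data $\mathcal D_T$ are specially prepared. We make no claim about generic perturbations, about the exterior of the nonsymmetric solutions in Corollary \ref{c:1}, or about the best value of $M_0$. The case $\gamma=4/3$ is not covered.
\end{remark}

\subsection{Overview and outline}
In \S\ref{s:ref} we study the dust solution and correct it for pressure. At time $\tau$ from the big bang or from collapse, the gas moves with speed of order $\tau^{-1/3}$ or less, and $\rho_d\lesssim\tau^{-2}$. Pressure therefore contributes a relative error of order $\kappa\tau^{-2(\gamma-4/3)}$. This is smallest at turnaround and at most of order $\kappa$ at both ends. The profile $\theta$ is chosen so that its derivatives cost only logarithms. By inverting the linearized dust equations repeatedly, we obtain approximate solutions whose error vanishes to any prescribed order at turnaround. Each inversion retains a factor of almost $(t/t_c)^{2/3}$, and this factor makes the initial perturbation small.

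In \S\ref{s:pert} we remove the error in seven steps. The equations for the difference form a hyperbolic system whose solutions grow at most like a fixed power of $1/\tau$ as one moves away from turnaround. The power does not depend on the order of the approximation. For a high order the source thus grows faster than any instability, and a weighted maximum principle controls the solution in both time directions. This proves Theorem \ref{t:1}. In \S\ref{s:bh} we determine the causal structure and prove Theorem \ref{t:2} and Corollary \ref{c:1}. Appendix \ref{s:app} states the standard results that we use.

\subsection{Related works}
The work \cite{Liu} belongs to a program on the nonlinear Jeans instability. That program includes a slightly nonlinear theory \cite{LiuShi}, Euler--Poisson flows with specially chosen inhomogeneous pressure and entropy \cite{LiuA,LiuB}, and quasilinear model equations \cite{LiuC,LiuShi2}. For polytropes on a torus, stability for $\gamma<4/3$ was observed numerically in \cite{FM} and proved in \cite{BFW}, where instability is conjectured for $\gamma>4/3$. For linear pressure laws, small data can form shocks on slowly expanding backgrounds \cite{FMOOW,OO}.

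For dust, collapse is described by the explicit solutions of \cite{Tolman,Bondi,OS}. Black holes growing from small fluctuations in such solutions are constructed in \cite{KH,HJ}. Our reference solution is of this known type, with a simultaneous big bang as in \cite{HJ}. The insertion of spherical regions into an FLRW spacetime goes back to Einstein and Straus \cite{ES}. With pressure, the formation of primordial black holes has a large heuristic and numerical literature; see \cite{Carr}. Trapped surfaces for Einstein--Euler are constructed in \cite{BL} from large data of bounded variation. They also follow from dust collapse by continuous dependence \cite{Sen}. That argument needs the pressure to be small depending on the perturbation, and it says nothing about the exterior at late times. For collisionless matter, collapse near the Oppenheimer--Snyder solution is treated in \cite{AR}. We know of no earlier result that produces a black hole from arbitrarily small localized perturbations of an expanding universe with a fixed positive pressure law.

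The idea of expanding around a collapsing dust solution, with the pressure made small by scaling, comes from Guo, Had\v zi\'c and Jang \cite{GHJ}, who treated Newtonian stars with $\gamma<4/3$. The use of a high order approximation to overcome a fixed growth rate is familiar from Grenier's work \cite{Grenier} and from Fuchsian methods \cite{Rendall}.

\subsection{Notations}\label{s:not}
We put $\sigma=\gamma-4/3$. In \S\S\ref{s:ref}--\ref{s:pert} we write $p$ for $p_\kappa$, we take $T$ larger than an absolute constant, and we work on
\[
\Omega=\{\tfrac12\le x\le10,\ 1\le t\le t_c-1\},\qquad \Omega_-=\Omega\cap\{s\le\tfrac12\},\qquad\Omega_+=\Omega\cap\{s\ge\tfrac12\}.
\]
The turnaround curve is $\cT=\{t=t_c/2\}$. Constants, including those in $\lesssim$ and $\asymp$, never depend on $\kappa$ or $T$. We have $\frac12\le\tau\le\Lambda$ and $s(1+\theta)\le\Lambda$. With $d=t_c-t$,
\[
\tau\asymp\Lambda=t\quad\text{on }\Omega_-,\qquad\qquad \tau\asymp d,\quad\Lambda\asymp d+\theta\quad\text{on }\Omega_+ .
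\]

Fix a smooth function $\zeta$ on $[0,1]$ with $\zeta=0$ on $[0,\frac14]$, $\zeta(\frac12)=\frac12$ and $\zeta=1$ on $[\frac34,1]$. Define
\[
X=\partial_x+\zeta(s)\theta'\partial_t .
\]
This field is tangent to the three curves $t=1$, $\cT$ and $t=t_c-1$.

For a weight $w$ we write $f\in S(w)$ if, for every product $Z$ of the fields $\tau\partial_t$ and $X$ (including the empty product) and every $\eps>0$,
\[
|Zf|\le C_{Z,\eps}\,w\,\Lambda^\eps .
\]
We write $f\sim w$ if $f\in S(w)$ and $1/f\in S(1/w)$. We abbreviate $\bigcap_{\eps>0}S(ws^{\beta-\eps})$ by $S(ws^{\beta-})$. For $\beta\le0$ this is used only where $x<9$. For $\beta>0$, and $w$ a product of powers of $\tau$ and $\Lambda$, an element of this class on $\{x<9\}$ extends smoothly by zero to $x\ge9$.

We use the following consequences of the product and chain rules. First, $S(w_1)S(w_2)\subset S(w_1w_2)$. Second, let $G$ have bounded derivatives of all positive orders on a convex set containing the values of $f,\tilde f\in S(1)$. Then $\tilde f-f\in S(w)$ implies $G(\tilde f)-G(f)\in S(w)$. Third, if $0<f\sim w$ and $|(f\partial_f)^jG|\le C_jf^\beta$ for all $j$, then $G(f)\in S(w^\beta)$.

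\section{The analysis of the reference solutions}\label{s:ref}

\subsection{The comoving equations and the flat background}
For metrics \eqref{e:metric} with $R'>0$ and $\Gamma>0$, the equations \eqref{e:EE} are equivalent to the Misner--Sharp system \cite{MS}
\begin{equation}\label{e:MS}
\dot R=NU,\qquad \dot U=-N\Bigl(\frac m{R^2}+4\pi Rp\Bigr)+\frac{\Gamma^2N'}{R'},\qquad \dot m=-4\pi R^2pNU,
\end{equation}
where
\begin{equation}\label{e:def}
\rho=\frac{m'}{4\pi R^2R'},\qquad \Gamma^2=1+U^2-\frac{2m}R,\qquad b=\frac{R'}\Gamma .
\end{equation}
By \eqref{e:eos}, on any fixed bounded range of densities and for small $\kappa$,
\begin{equation}\label{e:eosk}
\frac p\rho\asymp c^2\asymp\kappa\rho^{\gamma-1},\qquad |(\rho\partial_\rho)^jG|\le C_j\kappa\rho^{\gamma-1}\quad\text{for }G=\frac p\rho,\ c^2,\ 1-N,\ 1-\frac n\rho .
\end{equation}

We describe $(R,U,m)$ by a vector $\phi=(\phi_1,\phi_2,\phi_3)$ that measures its distance from the dust solution:
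\begin{equation}\label{e:phi}
z=xe^{\phi_3},\quad m=\tfrac29z^3,\quad R=z\tilde R,\quad U=z\tilde U,\quad \tilde R=a(1+\phi_1),\quad\tilde U=\dot a+\frac a\tau\phi_2 .
\end{equation}
Then
\begin{equation}\label{e:rho}
R'=e^{\phi_3}aQ(1+\phi_1)D,\qquad \frac\rho{\rho_d}=\frac{1+x\phi_3'}{(1+\phi_1)^3D},\qquad D=1+\frac xQ\Bigl(\phi_3'+\frac{\phi_1'}{1+\phi_1}\Bigr).
\end{equation}
Put $\Pi=6\pi\tilde R^2\tilde UpN$ and $\cE(\phi)=\cL\phi+\cN(\phi)$, where
\begin{align*}
\cL\phi&=\Bigl(\frac\tau a\partial_t(a\phi_1)-\phi_2,\ \ \frac{\tau^2}a\partial_t\Bigl(\frac a\tau\phi_2\Bigr)-\frac{4\tau^2}{9a^3}\phi_1,\ \ \tau\dot\phi_3\Bigr),\\
\cN_1&=\frac\tau a\bigl((1-N)\tilde U-\Pi\tilde R\bigr),\qquad\qquad \cN_3=\tau\Pi,\\
\cN_2&=\frac{2\tau^2}{9a^3}\Bigl(\frac1{(1+\phi_1)^2}-1+2\phi_1\Bigr)+\frac{\tau^2}a\Bigl(\frac{2(N-1)}{9\tilde R^2}+4\pi N\tilde Rp-\Pi\tilde U-\frac{\Gamma^2N'}{zR'}\Bigr).
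\end{align*}
Let $e_R,e_U,e_m$ be the errors in the three equations \eqref{e:MS}, that is, the left sides minus the right sides. Using $\ddot a=-2/(9a^2)$, we find
\begin{equation}\label{e:errors}
e_R=\frac{za}\tau\cE_1+\frac R\tau\cE_3,\qquad e_U=\frac{za}{\tau^2}\cE_2+\frac U\tau\cE_3,\qquad e_m=\frac{3m}\tau\cE_3 .
\end{equation}

For the flat solution \eqref{e:flrw}, the Friedmann equation says that $Y=(6\pi\bar\rho)^{-1/2}$ solves $\dot Y=\bar n/\bar\rho$ with $Y(1)=1$. For $x\ge9$ this solution is described by
\[
\bar\phi(t)=\Bigl((Y/t)^{2/3}-1,\ \tfrac23(t/Y)^{1/3}-\tfrac23,\ \tfrac13\log(\bar\rho/\bar n)\Bigr).
\]
Since $\dot Y=1+O(\kappa Y^{-2/3})$ by \eqref{e:eosk}, integration and repeated differentiation of the equation give
\begin{equation}\label{e:barphi}
|(t\partial_t)^j\bar\phi|\le C_j\kappa t^{-1/2}\qquad(t\ge1,\ j\ge0).
\end{equation}

\subsection{Estimates of the dust solution}
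By \eqref{e:cycloid}, $A(s)=A(1-s)$. Near $0$ we have $A=s^{2/3}G(s^{2/3})$, where $G$ is analytic, $G(0)=1$ and $dG(0)<0$. The function
\[
\psi=\tfrac23A-sA_s\qquad\text{solves}\qquad\psi_{ss}=\frac4{9A^3}\psi .
\]
Near $0$ it equals $-\frac23s^{4/3}\,dG(s^{2/3})$, so it is positive and increasing there. By the equation it remains so on $(0,1)$. Near $1$ it equals $(1-s)^{-1/3}(\frac23+O((1-s)^{2/3}))$.

Let $\mathcal C$ be the algebra of functions $F$ on $(0,1)$ for which all $(s(1-s)\partial_s)^jF$ are bounded, and put
\[
y_-=\frac{s^{2/3}}{1-s},\qquad y_+=\frac{(1-s)^{2/3}}s,\qquad q=\frac{\theta'}{t_c}.
\]
The expansions above show that
\begin{equation}\label{e:psi}
\psi/A=y_-F_0\qquad\text{with }F_0\in\mathcal C,\quad F_0\asymp1 .
\end{equation}

\begin{lemma}\label{l:dust}
\begin{enumerate}
\item If $F\in\mathcal C$ and $P$ is a polynomial in $x,q,q',q'',\dots$, then $Ps^\beta(1-s)^{\beta'}F\in S((1-s)^{\beta'}s^{\beta-})$ for all real $\beta,\beta'$.
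\item We have $\tau\sim\tau$ and $\zeta\theta'\in S(\Lambda)$. The derivative $\partial_t$ maps $S(w)$ to $S(w/\tau)$, and $\partial_x$ maps $S(w)$ to $S(w\Lambda/\tau)$.
\item The functions $\log(a/\tau^{2/3})$ and $\tau\dot a/a-\frac23$ are bounded and lie in $S(s^{2/3-})$.
\item We have $Q\ge1$, $Q\sim\Lambda/\tau$ and $|\tau\partial_t\log Q|\lesssim1$. On $\Omega_-$ we have $Q-1\in S(s^{2/3-})$. Consequently $\rho_d\sim(\tau\Lambda)^{-1}$ and $\rho_d\lesssim\tau^{-2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The choice of $\theta$ gives, for every $j$ and every $\eps>0$,
\begin{equation}\label{e:theta}
|\partial_x^j\theta|\lesssim(1+\theta)^{1+\eps},\qquad \theta\lesssim1+\theta',\qquad |\partial_x^jq|\lesssim(1+\theta)^\eps\le(\Lambda/s)^\eps .
\end{equation}
We have $\tau\partial_ts=s(1-s)$ and $Xs=q(\zeta-s)$, and $(\zeta-s)/(s(1-s))$ is smooth on $[0,1]$. Hence the span of the functions in (1) is invariant under both fields, and (1) follows from \eqref{e:theta}.

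Next, $\tau\partial_t\log\tau=1-2s$ and $X\log\tau=q\bigl(\zeta/s-(\zeta-s)/(1-s)\bigr)$. The last bracket is smooth on $[0,1]$ and vanishes at $0$. So both expressions lie in $S(1)$ by (1), and $\tau\sim\tau$. On the support of $\zeta$ we have $1+\theta\le4\Lambda$, so $\zeta\theta'\in S(\Lambda)$. The identity $\partial_x=X-(\zeta\theta'/\tau)\,\tau\partial_t$ completes (2).

Both functions in (3) have the form $s^{2/3}F(s)$ with $F\in\mathcal C$, so (1) applies.

Finally $Q=1+xq\,y_-F_0$ with $q\ge0$. This gives $Q\ge1$, the bound on $\tau\partial_t\log Q$, and the statement on $\Omega_-$. On $\Omega_+$ we write $Q=1+xs^{5/3}F_0\,\theta'/\tau$. Then $Q\in S(\Lambda/\tau)$, and $Q\asymp(\tau+\theta')/\tau\gtrsim\Lambda/\tau$ by \eqref{e:theta}.
\end{proof}

\subsection{The linearized operator}
We first record how the classes $S(w)$ behave under integration along the shells.

\begin{lemma}\label{l:int}
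Let $w$ be a continuous positive weight on $\Omega\cap\{x<9\}$. Suppose that $w\asymp w_-(x)t^{\beta_0}$ on $\Omega_-$ and $w\asymp w_+(x)\tau^{\beta_1}\Lambda^{\beta_2}$ on $\Omega_+$, with $\beta_2\le0$. In each of the three cases
\[
t_*=\begin{cases}t_c/2&\text{if }\beta_0<0\text{ and }\beta_1<0,\\ 1&\text{if }\beta_0\ge0\text{ and }\beta_1<0,\\ t_c-1&\text{if }\beta_0<0\text{ and }\beta_1+\beta_2\ge0,\end{cases}
\]
the operator $If=\int_{t_*}^tf\,dt/\tau$ maps $S(w)$ to $S(w)$.
\end{lemma}

\begin{proof}
The path of integration consists of at most two pieces. One runs from an end of the interval towards $\cT$, and the other runs from $\cT$ towards an end.

On a piece of the first kind, $w$ and $\Lambda$ are comparable to nondecreasing functions along the path. On $\Omega_+$ this follows from
\[
d^{\beta_1}(d+\theta)^{\beta_2}=d^{\beta_1+\beta_2}\Bigl(\frac d{d+\theta}\Bigr)^{-\beta_2}.
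\]
So integration costs at most a factor $\log(2+\tau)$. On a piece of the second kind and for small $\eps$, the function $w\Lambda^{2\eps}$ is comparable to a fixed negative power of $\tau$ times a function that is nondecreasing along the path. So the integral is controlled by the value at the endpoint. Together these give $|I(w\Lambda^\eps)|\lesssim w\Lambda^{2\eps}$.

Since $X$ is tangent to the curve $t=t_*$,
\[
\tau\partial_tIf=f,\qquad XIf=I\bigl(Xf+(q\zeta_s-X\log\tau)f\bigr).
\]
Here $q\zeta_s-X\log\tau\in S(1)$. The bounds for all derivatives follow by induction.
\end{proof}

Fix an integer $j_0\ge2$ with $1/j_0\le\sigma$, and define
\[
\alpha_1=\frac1{j_0+\frac12},\qquad\alpha_2=\frac1{j_0}-\alpha_1>0,\qquad\omega=\tau^{-\alpha_1}\Lambda^{-\alpha_2}.
\]
Then $(\tau\Lambda)^{-\sigma}\lesssim\omega$. Moreover, for each integer $j\ge1$,
\begin{equation}\label{e:gap}
\text{either}\quad j(\alpha_1+\alpha_2)\le1\quad\text{or}\quad j\alpha_1>1 .
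\end{equation}
The density \eqref{e:rho} depends on $\phi_3'$ without a factor $1/Q$. We therefore use the spaces
\[
\cX(w)=\{\phi\in S(w)^3:\phi_3'\in S(w)\},\qquad \cY(w)=S(w)\times S(w)\times S(w\tau/\Lambda).
\]

\begin{lemma}\label{l:green}
Let $j\ge1$. For $f\in\cY(\omega^js^{2/3-})$ there is $\varphi\in\cX(\omega^js^{2/3-})$, depending linearly on $f$, with $\cL\varphi=f$. If $f$ is independent of $x$ for $x\le8$, then so is $\varphi$.
\end{lemma}

\begin{proof}
We work on $x<9$ and extend by zero. Put $\psi_-(s)=\psi(s)$ and $\psi_+(s)=\psi(1-s)$. The vectors
\[
Y_\pm=A^{-1}\bigl(\psi_\pm,\ s(1-s)\partial_s\psi_\pm\bigr)
\]
are annihilated by the first two components of $\cL$. By \eqref{e:psi} their entries lie in $y_\pm\mathcal C$. The Wronskian of $\psi_-$ and $\psi_+$ is a nonzero constant, since one increases and the other decreases. Hence $\det(Y_-,Y_+)$ is a nonzero multiple of $s(1-s)A^{-2}$, and its reciprocal lies in $(y_-y_+)^{-1}\mathcal C$. By Lemma \ref{l:dust}(1),
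\[
(f_1,f_2)=g_-Y_-+g_+Y_+,\qquad g_\pm\in S(\omega^js^{2/3-}/y_\pm).
\]

We apply Lemma \ref{l:int} to $g_-$, $g_+$ and $f_3$, with $s^{2/3-\eps}$ in the weights. In all three cases $\beta_2=-j\alpha_2$, and the other exponents are
\[
\begin{array}{c|cc}
&\beta_0&\beta_1\\\hline
g_-&-j/j_0-\eps&1-j\alpha_1\\
g_+&\frac53-j/j_0-\eps&-\frac23-j\alpha_1\\
f_3&\frac23-j/j_0-\eps&-j\alpha_1
\end{array}
\]
By \eqref{e:gap}, each row falls under one case of that lemma, and the case is the same for all small $\eps>0$. With the corresponding base points, set
\[
(\varphi_1,\varphi_2)=(Ig_-)Y_-+(Ig_+)Y_+,\qquad\varphi_3=If_3 .
\]
Then $\cL\varphi=f$ and $\varphi\in S(\omega^js^{2/3-})^3$. The derivative $\varphi_3'=X\varphi_3-\zeta\theta'f_3/\tau$ lies in the same class, because $f_3$ carries the extra factor $\tau/\Lambda$. The construction depends on $x$ only through $f$ and $t_c$, which gives the last statement.
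\end{proof}

\subsection{Approximate solutions of arbitrary order}

\begin{lemma}\label{l:nonlin}
Let $\phi\in\kappa\cX(\omega)$ and $\varphi\in\kappa^j\cX(\omega^js^{2/3-})$ with $j\ge1$. For small $\kappa$, the functions $R'$, $\rho$ and $\Gamma^2$ associated with $\phi$ are positive, and
\[
\cN(\phi)\in\kappa\cY(\omega),\qquad\cN(\phi+\varphi)-\cN(\phi)\in\kappa^{j+1}\cY(\omega^{j+1}s^{2/3-}).
\]
\end{lemma}

\begin{proof}
By Lemma \ref{l:dust}, the vector $(\phi,\phi_3',\phi_3'/Q,\phi_1'/Q)$ lies in $\kappa S(\omega)$. In particular it is $O(\kappa)$ pointwise. By \eqref{e:rho}, the quantities $\log(\rho/\rho_d)$ and $\log(R'/(aQ))$ are smooth functions of this vector and of $x$. Also
\[
\Gamma^2=1+x^2\Bigl(\dot a^2-\frac4{9a}\Bigr)+\kappa S(\omega).
\]
The middle term is a constant multiple of $x^2t_c^{-2/3}$, so $\Gamma^2$ is close to $1$. We thus have
\[
\tilde R\sim\tau^{2/3},\quad\tilde U\in S(\tau^{-1/3}),\quad R'\sim\tau^{-1/3}\Lambda,\quad\rho\sim(\tau\Lambda)^{-1},\quad\Gamma^2\sim1 .
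\]
With $w_p=\kappa(\tau\Lambda)^{1-\gamma}$, the bounds \eqref{e:eosk} give
\[
1-N\in S(w_p),\qquad \tau^2p,\ \tau\Pi\in S(w_p\tau/\Lambda),\qquad \frac{\tau^2\Gamma^2N'}{azR'}\in S(\tau^{2/3}w_p).
\]
Now $w_p\lesssim\tau^{2/3}w_p\le\kappa(\tau\Lambda)^{-\sigma}\lesssim\kappa\omega$. The only other term in $\cN$ is quadratic in $\phi_1$. This proves the first inclusion.

Replace $\phi$ by $\phi+\varphi$. Each of $\tilde R,\tilde U,z,R',\Gamma^2,1-N,p$ changes by an element of its own class multiplied by $\kappa^j\omega^js^{2/3-}$. By Lemma \ref{l:dust}(2), so does $N'$. The change in the quadratic term contains a factor $\varphi_1$ and a factor in $\kappa S(\omega)$. This proves the second inclusion.
\end{proof}

\begin{proposition}\label{p:approx}
Let $J\ge1$. For $\kappa$ small depending on $J$, there is $\phi^{J}\in\kappa\cX(\omega)$, independent of $x$ for $x\le8$, such that
\[
\phi^J-(1-\zeta(s))\bar\phi(t)\in\kappa\cX(\omega s^{2/3-}),\qquad\cE(\phi^J)\in\kappa^J\cY(\omega^Js^{2/3-}).
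\]
\end{proposition}

\begin{proof}
Let $\phi^1=(1-\zeta(s))\bar\phi(t)$. It is supported in $s\le3/4$, where $\tau\asymp\Lambda\asymp t$. So $\phi^1\in\kappa\cX(\omega)$ and $\cL\phi^1\in\kappa\cY(\omega)$ by \eqref{e:barphi}. Lemma \ref{l:nonlin} then gives the required bound for $\cE(\phi^1)$ where $s\ge1/4$.

Where $s\le1/4$ we have $\phi^1=\bar\phi(t)$. By Lemma \ref{l:dust},
\[
\mathbf q=\bigl(s,\ \log(a/\tau^{2/3}),\ \tau\dot a/a-\tfrac23,\ \log Q\bigr)\in S(s^{2/3-}).
\]
The first three components are bounded and the last is nonnegative. Apart from the term containing $N'$, the expression $\cE(\phi^1)$ is a function $G(t,\mathbf q)$. Each term of $G$ has a factor from \eqref{e:barphi} or from \eqref{e:eosk}. Hence
\[
|(t\partial_t)^i\partial_{\mathbf q}^lG|\lesssim\kappa t^{-1/2}
\]
on the segment from $0$ to $\mathbf q$. Also $G(t,0)=0$, because the flat solution is exact. Thus $G(t,\mathbf q)\in\kappa S(t^{-1/2}s^{2/3-})$. For the same reason $N(\rho)-N(\bar\rho)\in\kappa S(t^{2-2\gamma}s^{2/3-})$. So the term containing $N'$ lies in $\kappa S(t^{-2\sigma}s^{2/3-})$. Since $\omega\asymp t^{-1/j_0}$ here, the case $J=1$ follows.

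Given $\phi^j$, solve $\cL\varphi=-\cE(\phi^j)$ by Lemma \ref{l:green} and put $\phi^{j+1}=\phi^j+\varphi$. Then $\cE(\phi^{j+1})=\cN(\phi^j+\varphi)-\cN(\phi^j)$, and Lemma \ref{l:nonlin} applies. If $\phi^j$ is independent of $x$ for $x\le8$, then $N'=0$ there. So $\cE(\phi^j)$ and $\varphi$ are independent of $x$ there as well.
\end{proof}

\section{The analysis of the perturbed solutions}\label{s:pert}

This section proves Theorem \ref{t:1}. Hats denote the quantities defined by $\phi^J$. The order of choices matters. In Steps 3 and 4 we find constants $C_0,C_1$ that do not depend on $J$. We then fix $J$, and finally we take $\kappa$ small.

\subsection{Step 1: A first order system}
Let $\nu=\log n$ and $\eta=\log(nR^2b)$. We regard $(U,\nu,R,m,\eta)$ as independent unknowns, with $b=e^{\eta-\nu}R^{-2}$ and $\Gamma=(1+U^2-2m/R)^{1/2}$. Consider
\begin{equation}\label{e:sys}
\begin{gathered}
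\dot U+\frac{N\Gamma c^2}b\nu'=-N\Bigl(\frac m{R^2}+4\pi Rp\Bigr),\qquad \dot\nu+\frac N{\Gamma b}U'=-\frac{2NU}R,\\
\dot R=NU,\qquad\dot m=-4\pi R^2pNU,\qquad\dot\eta=0,
\end{gathered}
\end{equation}
together with the constraint quantities
\[
\mathcal K_1=R'-\Gamma b,\qquad\mathcal K_2=m'-4\pi R^2\rho\,\Gamma b .
\]
By \eqref{e:Nn}, $N'=-Nc^2\nu'=-Np'/(\rho+p)$. Hence \eqref{e:sys} implies $\dot\Gamma=UN'/b$ and $\dot b=NU'/\Gamma$, so that $\partial_t(\Gamma b)=(NU)'$. Using also $\dot\rho=(\rho+p)\dot\nu$, we obtain
\begin{equation}\label{e:constr}
\dot{\mathcal K}_1=0,\qquad\dot{\mathcal K}_2=-8\pi RpNU\,\mathcal K_1 .
\end{equation}
A solution of \eqref{e:sys} with $\mathcal K_1=\mathcal K_2=0$ solves \eqref{e:MS}--\eqref{e:def}.

The approximate solution satisfies both constraints, by \eqref{e:def}. Its errors in the equations for $R,U,m$ are given by \eqref{e:errors}. Differentiating \eqref{e:def} in time shows that its errors in the other two equations are, with hats omitted,
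\begin{align*}
e_\nu&=\frac\rho{\rho+p}\Bigl(\frac{e_m'}{m'}-\frac{2e_R}R-\frac{e_R'}{R'}\Bigr),\\
e_\eta&=e_\nu+\frac{2e_R}R+\frac{e_R'}{R'}-\frac1{\Gamma^2}\Bigl(Ue_U-\frac{e_m}R+\frac{me_R}{R^2}\Bigr).
\end{align*}
Here $\hat m'\sim1$ and $\hat R'\sim\tau^{-1/3}\Lambda$. Also $e_m\in\kappa^JS(\omega^Js^{2/3-}/\Lambda)$, which compensates for the derivative in $e_m'$. Therefore
\begin{equation}\label{e:res}
\tau^{1/3}e_R,\quad\tau^{4/3}e_U,\quad\tau e_m,\quad\tau e_\nu,\quad\tau e_\eta\ \in\ \kappa^JS(\omega^Js^{2/3-}).
\end{equation}

\subsection{Step 2: Data on the turnaround curve}
The curve $\cT$ is not a level set of $t$, so the constraints on it involve the evolution equations. We adjust $\hat\nu$ and $\hat\eta$ to account for this.

\begin{lemma}\label{l:data}
One can change $\hat\nu$ and $\hat\eta$ by elements of $\kappa^JS(\omega^J)$, supported in $\{\frac14\le s\le\frac34,\ x\ge8\}$, with the following effect. The bounds \eqref{e:res} still hold, and every solution of \eqref{e:sys} that agrees with the approximate solution on $\cT$ satisfies $\mathcal K_1=\mathcal K_2=0$ on $\cT$.
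\end{lemma}

\begin{proof}
On $\cT$ we have $X=\partial_x+h\partial_t$ with $h=\theta'/2\in S(\tau)$, and $\Lambda\asymp\tau$. Prescribe $(R,U,m)=(\hat R,\hat U,\hat m)$ on $\cT$; this also prescribes $XR$ and $Xm$. For a solution of \eqref{e:sys}, the constraints on $\cT$ are equivalent to
\begin{equation}\label{e:dataeq}
\Gamma b=XR-hN(\rho)U,\qquad\Phi(\rho):=\rho\,XR-hU\,n(\rho)-\frac{Xm}{4\pi R^2}=0 .
\end{equation}
We have $XR=\hat R'+h(\hat NU+e_R)$ and $Xm=\hat m'+h(e_m-4\pi R^2\hat p\hat NU)$. Hence
\[
\Phi(\hat\rho)=h\Bigl(\hat\rho e_R-\frac{e_m}{4\pi R^2}\Bigr),\qquad\frac{d\Phi}{d\rho}=\hat R'+he_R+hU(\hat N-N(\rho)).
\]
Write $\rho=\hat\rho(1+r)$ and divide by $\hat\rho\hat R'$. The second equation in \eqref{e:dataeq} becomes
\[
r+f_0(x)+rf_1(x,r)=0 .
\]
Here $f_0\in\kappa^JS(\omega^J)$, while $f_1$ and all its $r$-derivatives lie in $\kappa S(\omega)$ for $|r|\le\frac12$. For small $\kappa$ the contraction principle gives a unique solution. Differentiating the equation along $\cT$ shows that $r\in\kappa^JS(\omega^J)$. The first equation in \eqref{e:dataeq} then gives $b/\hat b-1\in\kappa^JS(\omega^J)$. Both corrections vanish where $h=0$.

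Extend the resulting changes of $\hat\nu$ and $\hat\eta$ off $\cT$ by multiplying them by $4\zeta(1-\zeta)$. On the support of this factor $\tau\asymp\Lambda$. So each term of \eqref{e:sys} changes by an amount allowed in \eqref{e:res}.
\end{proof}

From now on hats refer to the adjusted approximate solution.

\subsection{Step 3: Perturbation equations}
Let $\mu=\hat c\,\tau^{1/3}$, which is an inverse Mach number. By \eqref{e:eosk}, $\hat c\sim\kappa^{1/2}(\tau\Lambda)^{(1-\gamma)/2}$. Hence
\begin{equation}\label{e:mu}
\mu\in\kappa^{1/2}S(\Lambda^{-\sigma/2}),\qquad\mu^{-1}\in\kappa^{-1/2}S(\Lambda^{\gamma-1}).
\end{equation}
Define $v=(v_1,\dots,v_5)$ by
\[
U=\hat U+\hat cv_1,\quad\nu=\hat\nu+v_2,\quad R=\hat R+\hat c\tau v_3,\quad m=\hat m+\mu v_4,\quad\eta=\hat\eta+v_5 .
\]
Write $[G]=G-\hat G$. Then \eqref{e:sys} reads $\dot v+\bA v'=\bF+\bH$. The only nonzero entries of $\bA$ are
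\[
\bA_{12}=\lambda\ell,\qquad\bA_{21}=\lambda/\ell,\qquad\text{where}\quad\lambda=\frac{Nc}b,\quad\ell=\frac{\Gamma c}{\hat c}.
\]
The source is $\bH=-\bigl(e_U/\hat c,\ e_\nu,\ e_R/(\hat c\tau),\ e_m/\mu,\ e_\eta\bigr)$, and
\begin{align*}
\bF_1&=-\frac{\partial_t\hat c}{\hat c}v_1-\frac{\hat\nu'}{\hat c}\Bigl[\frac{N\Gamma c^2}b\Bigr]-\frac1{\hat c}\Bigl[N\Bigl(\frac m{R^2}+4\pi Rp\Bigr)\Bigr],\\
\bF_2&=-\frac{N\hat c'}{\Gamma b}v_1-\hat U'\Bigl[\frac N{\Gamma b}\Bigr]-2\Bigl[\frac{NU}R\Bigr],\\
\bF_3&=-\frac{\partial_t(\hat c\tau)}{\hat c\tau}v_3+\frac{[NU]}{\hat c\tau},\qquad \bF_4=-\frac{\dot\mu}\mu v_4-\frac{4\pi}\mu[R^2pNU],\qquad\bF_5=0 .
\end{align*}
In particular $\bF(t,x,0)=0$.

We multiply the source by a smooth function $\chi(x)$ that equals $0$ for $x\le1$ and $1$ for $x\ge2$. Thus we solve
\begin{equation}\label{e:v}
\dot v+\bA(t,x,v)v'=\bF(t,x,v)+\chi\bH,\qquad v|_\cT=0 .
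\end{equation}
The source is supported in $1\le x\le9$. The center will be restored in Step 7.

\begin{lemma}\label{l:coef}
For $|v|\le1$, the following inclusions hold together with all $v$-derivatives:
\begin{equation}\label{e:classes}
\lambda\in\kappa^{1/2}S(\Lambda^{-1-\sigma/2}),\qquad\ell,\ \ell^{-1},\ \tau\bF\in S(1).
\end{equation}
Moreover $\tau\bH\in\kappa^{J-1/2}S(\Lambda^{\gamma-1-J\alpha_2}s^{2/3-})$. There is $C_0\ge1$, independent of $J$, such that for $\kappa$ small depending on $J$,
\begin{equation}\label{e:C0}
\ell+\ell^{-1}+|\partial_v\ell|+\tau|\partial_t\ell|+\tau|\partial_v\bF|\le C_0 .
\end{equation}
\end{lemma}

\begin{proof}
The statement about $\bH$ follows from \eqref{e:res} and \eqref{e:mu}.

The corrections to the dust solution are $O(C_J\kappa)$, together with their $\tau\partial_t$-derivatives. So for small $\kappa$, Lemma \ref{l:dust} gives, with constants independent of $J$,
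\begin{gather*}
\hat R\asymp\tau^{2/3},\qquad\hat m\asymp\hat\Gamma\asymp\hat N\asymp1,\qquad|\hat U|\lesssim\tau^{-1/3},\qquad\hat p\lesssim\hat c^2\tau^{-2},\\
\tau\bigl|\partial_t(\log\hat R,\ \tau^{1/3}\hat U,\ \hat m,\ \hat\nu,\ \log\hat c)\bigr|\lesssim1 .
\end{gather*}
The equation for $\nu$ and \eqref{e:res} then give $\tau|\hat U'|/\hat b\lesssim1$.

By the definition of $v$ and \eqref{e:eosk}, the $v$-derivatives of $\log R$, $\log m$, $\tau^{1/3}U$, $\log\Gamma$ and $\log N$ are $O(\mu)$. Those of $\log c$, $\log p$ and $\log b$ are $O(1)$. Since $\tau^2p\lesssim\mu$, it follows that
\begin{gather*}
\Bigl|\partial_v\Bigl(N\Bigl(\frac m{R^2}+4\pi Rp\Bigr)\Bigr)\Bigr|\lesssim\frac{\hat c}\tau,\qquad|\partial_v(NU)|\lesssim\hat c,\\
\Bigl|\partial_v\frac{NU}R\Bigr|+\Bigl|\hat U'\partial_v\frac N{\Gamma b}\Bigr|\lesssim\frac1\tau,\qquad|\partial_v(R^2pNU)|\lesssim\frac\mu\tau .
\end{gather*}
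Two terms of $\bF$ remain, namely those containing $\hat\nu'$ and $\hat c'$. Since $b\sim\tau^{-1/3}\Lambda$ and $\hat\nu',\hat c'/\hat c\in S(\Lambda/\tau)$, they lie in $S(\mu/\tau)$ with all their $v$-derivatives. By \eqref{e:mu}, they contribute at most $1$ to $\tau|\partial_v\bF|$ once $\kappa$ is small. The bounds for $\ell$ follow from the same list. This proves \eqref{e:C0}.

Except for the inequalities $\asymp$, which become $\sim$, every bound used above is also an inclusion in the corresponding class $S$, by Lemma \ref{l:dust} and Proposition \ref{p:approx}. These inclusions persist under further $v$-derivatives. Together with $\lambda\in S(\mu/\Lambda)$, this gives \eqref{e:classes}.
\end{proof}

\subsection{Step 4: A weighted estimate}
We foliate the two regions by curves $t=t_\vs(x)$, defined by
\[
t_\vs=\frac{t_c}2+\vs\Bigl(\frac{t_c}2-1\Bigr)\quad\text{on }\Omega_+,\qquad\frac1{t_\vs}=\vs+(1-\vs)\frac2{t_c}\quad\text{on }\Omega_- .
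\]
In both cases $\vs=0$ is $\cT$ and $\vs=1$ is the far boundary. By \eqref{e:theta}, $|\partial_x^jt_\vs|\lesssim\Lambda^{1+\eps}$ for $j\ge1$, uniformly in $\vs$. So by \eqref{e:classes}, for small $\kappa$,
\begin{equation}\label{e:slope}
(\lambda+|\bA|)|t_\vs'|\le\tfrac14\quad\text{on }\Omega_\pm,\qquad\lambda\theta'\le\tfrac14\quad\text{on }\Omega_+ .
\end{equation}
The matrix $\operatorname{diag}(1,\ell^2,1,1,1)$ symmetrizes $\bA$, and the characteristic speeds are $0$ and $\pm\lambda$. By \eqref{e:slope}, the leaves are spacelike for \eqref{e:v}. Thus \ref{A1} applies with $\vs$ as the time variable.

Call a curve acoustic if $|dx/dt|\le\lambda$ on it. Along such a curve in $\Omega_+$, the function $d$ decreases at rate at least $3/4$. Since $\lambda\lesssim\kappa^{1/2}\tau^{-1-\sigma/4}$, we obtain, for small $\kappa$,
\begin{equation}\label{e:travel}
\int\lambda\,|dt|\le C\kappa^{1/2}\le\tfrac14\qquad\text{along every acoustic curve in }\Omega_\pm .
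\end{equation}
In particular our solutions will be supported in $\frac34\le x\le\frac{37}4$, so no boundary conditions in $x$ are needed.

\begin{lemma}\label{l:max}
There is $C_1\ge1$, depending only on $C_0$, such that the following holds for small $\kappa$. Let $v$ solve the equation in \eqref{e:v} on a slab $\vs_0\le\vs\le\vs_1$ of $\Omega_\pm$, with $|v|+|v'|\le1$. Let $y$ be a smooth solution of $\dot y+\bA(t,x,v)y'=f$, compactly supported away from the sides of the slab. Suppose that a constant $E$ and functions $\varpi>0$ and $\beta\ge1$ satisfy
\[
\tau|f|\le\beta|y|+E\varpi,\qquad\pm\tau(\partial_t+\lambda_i\partial_x)\log\varpi\ge C_1\beta\quad\text{for }\lambda_i\in\{0,\lambda,-\lambda\},
\]
and that $|y|\le E\varpi$ on $\vs=\vs_0$. Then $|y|\le C_1E\varpi$ on the slab.
\end{lemma}

\begin{proof}
We take $J$ large enough that $\tau|\bH|\lesssim\kappa$, as we shall in \eqref{e:H}. The equation for $v$ and Lemma \ref{l:coef} give $\tau|\dot v|\le C_0+1$. They also give $\tau\lambda(|\partial_x\ell|+|v'|)\le1$. So the derivative of $\ell(t,x,v(t,x))$ along any characteristic is at most $C/\tau$, where $C$ depends only on $C_0$. The components of
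\[
\tilde y=(y_1+\ell y_2,\ y_1-\ell y_2,\ y_3,\ y_4,\ y_5)
\]
therefore satisfy, with the respective speeds $\lambda_i$,
\[
\tau|(\partial_t+\lambda_i\partial_x)\tilde y_i|\le C\bigl(\beta\max_l|\tilde y_l|+E\varpi\bigr).
\]
Consider a point and an index at which $|\tilde y_i|/\varpi$ attains a positive maximum. If the point is not on the first leaf, this ratio has a nonnegative derivative there along the characteristic, in the direction of increasing $\vs$. Hence $C_1\beta|\tilde y_i|\le C(\beta|\tilde y_i|+E\varpi)$. For $C_1\ge2C$ this gives $|\tilde y_i|\le E\varpi$. Finally $|y|$ and $|\tilde y|$ are comparable, with constants depending only on $C_0$.
\end{proof}

We now fix $K=4C_1(C_0+1)$ and then $J\ge2$ with $J\alpha_2\ge K+\gamma+2$. By Lemma \ref{l:coef},
\begin{equation}\label{e:H}
\tau\bH\in\kappa S(\Lambda^{-K-3}s^{2/3-}).
\end{equation}

We shall apply Lemma \ref{l:max} to $v$ and to $y=v'$, which solves
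\begin{equation}\label{e:v1}
\dot y+\bA y'=(\partial_v\bF)y-(\partial_x\bA+\partial_v\bA\cdot y)y+\partial_x\bF+(\chi\bH)' .
\end{equation}
For $|y|\le1$ and small $\kappa$, the first two terms on the right are at most $(C_0+1)|y|/\tau$. Since $\bF(t,x,0)=0$, the third is at most $C(\Lambda/\tau)\Lambda^\eps|v|/\tau$. On a leaf where $v=0$ we have $v'+t_\vs'\dot v=0$, and hence
\begin{equation}\label{e:leaf}
(1-t_\vs'\bA)v'=-t_\vs'\chi\bH .
\end{equation}

\subsection{Step 5: The solution in the collapsing region}

\begin{proposition}\label{p:plus}
Problem \eqref{e:v} has a smooth solution on $\Omega_+$, and $|v|+|v'|\lesssim\kappa\Lambda^{-1/2}$.
\end{proposition}

\begin{proof}
First multiply the source by a cutoff function of $t_c/S$, where $S$ is large. This preserves \eqref{e:H} on $\Omega_+$, uniformly in $S$. By \eqref{e:slope}, $t_c$ changes by a bounded factor along any acoustic curve in $\Omega_+$. So the local solution has compact support in $x<9$. Consider a slab on which $|v|+|v'|\le1$.

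For $l\ge0$ put $\varpi_l=d^{-K}(d+\theta)^{-l}$. By \eqref{e:slope}, along each characteristic $d$ decreases at rate at least $3/4$, and $d+\theta$ decreases too. Since $\tau\ge d/2$,
\[
\tau(\partial_t+\lambda_i\partial_x)\log\varpi_l\ge K/4=C_1(C_0+1).
\]
We may therefore use Lemma \ref{l:max} with $\beta=C_0+1$.

By \eqref{e:H}, $\tau|\bH|\lesssim\kappa\varpi_2$. Hence $|v|\lesssim\kappa\varpi_2$. In \eqref{e:v1} we then have
\[
\tau|\partial_x\bF|+\tau|(\chi\bH)'|\lesssim\Lambda^{3/2}|v|+\kappa\Lambda^{-K-1}\lesssim\kappa\varpi_{1/2}.
\]
By \eqref{e:leaf}, $|v'|\lesssim\kappa\Lambda^{-K-1}$ on $\cT$. So $|v'|\lesssim\kappa\varpi_{1/2}$.

For small $\kappa$ these bounds give $|v|+|v'|\le1/2$. By continuity and \ref{A1}, the solution exists up to $\vs=1$. On any compact set it is independent of $S$ for large $S$, by finite speed of propagation. We let $S\to\infty$.
\end{proof}

\subsection{Step 6: The solution in the expanding region}

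\begin{proposition}\label{p:minus}
Problem \eqref{e:v} has a smooth solution on $\Omega_-$ such that, for all $j\ge0$ and $0<\eps\le\frac13$,
\begin{equation}\label{e:minus}
|\partial_x^jv|\le C_{j,\eps}\,\kappa T^{-2/3+\eps}\,t^{-K-1/(j+1)} .
\end{equation}
The smallness required of $\kappa$ does not depend on $j$ or $\eps$.
\end{proposition}

\begin{proof}
For $x\ge9$ the leaf $\vs=0$ lies at $t=\infty$. We therefore first prescribe $v=0$ on a leaf $\vs=\vs_0>0$, and prove bounds that are uniform in $\vs_0$. Put $E_\eps=\kappa T^{-2/3+\eps}$. On $\Omega_-$ we have $\tau\asymp\Lambda=t$ and $s\le t/T$. So \eqref{e:H} gives
\begin{equation}\label{e:Hm}
t\,|(t\partial_t)^i\partial_x^j(\chi\bH)|\lesssim E_\eps t^{-K-2}.
\end{equation}

Suppose that $|v|+|v'|\le1$ on a slab. Apply Lemma \ref{l:max} with $\beta=C_0+1$, first to $v$ with $\varpi=t^{-K-1}$, and then to $v'$ with $\varpi=t^{-K-1/2}$. In the second application we use \eqref{e:v1} and \eqref{e:leaf}. This proves \eqref{e:minus} for $j=0,1$. Taking $\eps=\frac13$ and $\kappa$ small gives $|v|+|v'|\le\frac12$. So the solution exists up to $t=1$. We do not decrease $\kappa$ again in this proof.

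Let $j\ge2$ and assume \eqref{e:minus} for all lower orders. Then $y=\partial_x^jv$ solves $\dot y+\bA y'=f_j$, where
\[
f_j=(\partial_v\bF)y-j(\partial_x\bA+\partial_v\bA\cdot v')y-(\partial_v\bA\cdot y)v'+\partial_x^j(\chi\bH)+\cdots .
\]
Each omitted term is a derivative of a coefficient, of size $O(t^{-1+\eps'})$ for any $\eps'>0$, multiplied by at least one factor $\partial_x^iv$ with $0\le i<j$. Taking $\eps'=\frac1j-\frac1{j+1}$, we find
\[
\tau|f_j|\le(C_0+C_jt^{-\sigma/4})|y|+C_{j,\eps}E_\eps t^{-K-1/(j+1)} .
\]

To bound $y$ on the first leaf, let $g_i(x)$ be the restriction of $\partial_x^iv$ to that leaf. Then $g_0=0$ and
\[
(1-t_{\vs_0}'\bA)g_{i+1}=g_i'-t_{\vs_0}'f_i,
\]
where $f_i$ involves only $g_0,\dots,g_i$ and the source. By induction, \eqref{e:slope}, \eqref{e:Hm} and $|\partial_x^lt_{\vs_0}|\lesssim t^{1+\eps'}$, each $g_i$ and each of its derivatives is $O(E_\eps t^{-K-2+\eps'})$ for every $\eps'>0$.

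We now apply Lemma \ref{l:max} with $\beta=C_0+C_jt^{-\sigma/4}$ and
\[
\varpi=t^{-K-1/(j+1)}\exp\bigl(8C_1C_j\sigma^{-1}t^{-\sigma/4}\bigr).
\]
The exponential lies between two positive constants. This proves \eqref{e:minus}.

The equation now bounds all time derivatives, uniformly on bounded sets. As $\vs_0\to0$, a subsequence converges with all derivatives on compact subsets of $\{\vs>0\}$. By the uniform bounds, the limit extends smoothly to $\cT$ and vanishes there.
\end{proof}

\subsection{Step 7: Proof of Theorem \ref{t:1}}
The solutions on $\Omega_+$ and $\Omega_-$ have the same data on the noncharacteristic curve $\cT$. They therefore join smoothly, and they define a solution of \eqref{e:sys} for $x\ge2$.

For $2\le x<9$ the constraints hold on $\cT$ by Lemma \ref{l:data}. They hold for all $t$ by \eqref{e:constr}. For $x\ge9$ the approximate solution is the flat one, so $|\mathcal K_1|+|\mathcal K_2|\lesssim t^2(|v|+|v'|)$. This tends to zero as $t\to\infty$, by \eqref{e:minus}. Hence \eqref{e:constr} gives first $\mathcal K_1=0$ and then $\mathcal K_2=0$. We have thus solved \eqref{e:EE} for $x\ge2$. By \eqref{e:travel} the solution equals \eqref{e:flrw} for $x\ge19/2$, and we extend it by \eqref{e:flrw}.

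On the segment $\{t=T/2,\ 2\le x\le8\}$ of $\cT$, the quantities $R/x$, $U/x$, $m/x^3$ and $\rho$ are constant, and the constraints hold. These are the data of an FLRW solution with $\mathsf k=(2m/R-U^2)/x^2$. On this segment $\dot a=0$ and $a\asymp T^{2/3}$, and $\phi^J=O(\kappa)$. So $\mathsf k\asymp T^{-2/3}$. By \eqref{e:travel} and uniqueness, our solution coincides with this FLRW solution for $3\le x\le7$. The latter exists for all $1\le t\le T-1$, since its scale factor $R/x$ stays between positive bounds. We use it to define the solution for $x\le3$, where it is smooth in Cartesian coordinates. This proves (1).

Propositions \ref{p:plus} and \ref{p:minus}, with the equation, give $|v|+|v'|+\tau|\dot v|\lesssim\kappa\Lambda^{-1/2}$. Together with $\phi^J\in\kappa\cX(\omega)$, \eqref{e:rho}, \eqref{e:eosk} and $R'=\Gamma b$, this yields \eqref{e:main} for $x\ge3$, with $\delta=\alpha_2/2$. For the term containing $\partial_t\log b$ we use that $\dot a^2-4/(9a)$ does not depend on $t$. For $x\le3$ the left side of \eqref{e:main} is independent of $x$. This proves (2).

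On $t=1$ we have $s\le1/T$. By Lemma \ref{l:dust}, Proposition \ref{p:approx} and \eqref{e:minus}, the functions $a-1$, $\dot a-\frac23$, $\tau-1$, $\phi^J-\bar\phi$ and $v$ are $O(T^{-2/3+\eps})$ in every $C^j$. The Cauchy data are smooth functions of these quantities and their $x$-derivatives, because $\dot R=NU$ and $\dot b=NU'/\Gamma$. Near the center they are FLRW data, whose parameters obey the same bound. This proves (3).\qed

\section{The black hole}\label{s:bh}

We now prove Theorem \ref{t:2}. Put $L=M/162$ and rescale as in \S\ref{s:main}. The rescaled mass is $M_1=162=\frac29\cdot9^3$. So $B=\{x<9\}$ and $B'=\{x<10\}$. For large $M$ we have $\kappa\le\kappa_0$, and $\Sigma_0=\{t=t_0\}$ with $t_0<1$. We use the solution of Theorem \ref{t:1}; the parameter $T$ of Theorem \ref{t:2} is $L$ times the present one.

\subsection{Extension to the initial slice}
In the unscaled FLRW solution, at large proper time $\mathsf t$, the scale factor is comparable to $\mathsf t^{2/3}$ and $c\lesssim\mathsf t^{1-\gamma}$. Since $\gamma>4/3$, sound travels a finite comoving distance to the future of $\Sigma_0$. One unit of $x$ has length proportional to $M^{1/3}$ on $\Sigma_0$. So for $M\ge M_0$, sound moves by less than $1/4$ in $x$ during $[t_0,1]$. This fixes $M_0$, together with finitely many smallness conditions on $\kappa$ below.

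Fix $M$ and let $T$ be large. We solve \eqref{e:sys} backwards from $t=1$ to $t=t_0$, after cutting off the perturbation in $x\le2$. By \ref{A1} and Theorem \ref{t:1}(3), the solution exists and is $O(T^{-2/3+\eps})$-close to the flat one in every $C^j$. For $x\ge3$ it does not depend on the cutoff, and it satisfies the constraints by \eqref{e:constr}. By finite speed of propagation, it is the flat solution for $x\ge10$ and the closed FLRW solution for $3\le x\le6$. We extend it to the center as before.

Let $\mathcal D_T$ be its data on $\Sigma_0$. The upper bound in \eqref{e:size} holds. The lower bound holds because the scalar curvature of $\Sigma_0$ at the center is $6\mathsf k/\mathsf a^2\asymp T^{-2/3}$.

\subsection{Trapped surfaces and the exterior}
Let $\cM_0=\{t_0\le t<t_c-1\}$ and $\cF=\{x\ge10\}$. Consider the layer $\mathcal Z=\{1\le d<2\}$, where $d=t_c-t$. It lies in $x<9$. Uniformly on $\mathcal Z$, as $T\to\infty$,
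\[
a=(1+o(1))d^{2/3},\qquad\dot a=-(\tfrac23+o(1))d^{-1/3},\qquad a'=(\tfrac23+o(1))d^{-1/3}\theta' .
\]
By \eqref{e:main}, for $t\ge1$ and $x\le10$,
\begin{equation}\label{e:Gamma}
|\Gamma^2-1|\lesssim t_c^{-2/3}+\kappa\Lambda^{-\delta}.
\end{equation}
The null expansions of the symmetry spheres are positive multiples of $U\pm\Gamma$. Since $3\cdot\frac23\cdot2^{-1/3}>\frac32$, every sphere in $\mathcal Z$ with $x\ge3$ is trapped.

Where $\theta'\neq0$ we have $x\ge8$, so that $R'\ge4\theta'$ on $\mathcal Z$. Causal curves satisfy $|dx/dt|\le N/b=N\Gamma/R'$. Hence $|dt_c/dt|\le1/3$ along causal curves in $\mathcal Z$, and
\begin{equation}\label{e:layer}
d\text{ is strictly decreasing along future directed causal curves in }\mathcal Z .
\end{equation}

For $t$ in a bounded interval, the coordinate speed of causal curves in $\cM_0$ is bounded. So a past inextendible causal curve has a limit point in $\{t_0\le t\le t_c-1\}$. By \eqref{e:layer} this point does not lie on $d=1$, so the curve reaches $\Sigma_0$. Thus $\cM_0$ is a globally hyperbolic development of $\mathcal D_T$, and by \ref{A2} it is an open subset of $\cM$. Since $\Sigma_0$ is a Cauchy surface for both, $\cM_0$ contains the causal past in $\cM$ of each of its points. This proves (1). By \eqref{e:layer} it also gives
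\begin{equation}\label{e:ext}
J^-(\cF)\subset\mathcal W:=\{t_0\le t\le t_c-2\}\subset\cM_0 .
\end{equation}
In particular the trapped spheres found above lie in $\mathcal B$. Every fluid line with $x<9$ enters $\mathcal Z$, and hence $\mathcal B$.

The fluid line through $(t,\mathbf x)$ starts at $\mathbf x\in\Sigma_0$ and has length at least $(t-1)/2$. The causal past of a compact subset of $\cM$ is compact and has bounded time separation from $\Sigma_0$. Hence $t$ and $x$ are bounded along any sequence in $\mathcal W$ that converges in $\cM$. So $\mathcal W$ is closed in $\cM$. The sets $\mathcal W\cap\{t\le2S+1,\ x\le10\}$ are compact. This proves the first statement in (3).

\subsection{The event horizon}
Outgoing radial light rays solve $dx/dt=N/b$. By comparison, a point of $\cM_0\setminus\cF$ lies in $J^-(\cF)$ exactly when its outgoing ray reaches $x=10$. We then say that the ray escapes.

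For $1\le t\le500$ and large $T$, \eqref{e:main} gives $N/b\ge\frac12t^{-2/3}$. So all rays through points with $t\le1$ escape. The rays leaving the center are ordered, and escaping is an open condition. Hence there is a time $t_h\in(1,T-2]$ such that the ray leaving the center at time $t$ escapes exactly when $t<t_h$. The ray leaving at $t_h$ is a limit of escaping rays, so it stays in $\mathcal W$. It does not escape, so it stays in $x<10$. It therefore exists for all $t\ge t_h$. It generates $\cH$, and $\mathcal B$ does not meet $\Sigma_0$.

On $\cM_0\cap\{x\le10\}$ we have $\Lambda\ge t-T$ and $t_c>t$. By \eqref{e:main} and \eqref{e:Gamma}, $N\to1$ and $\Gamma\to1$ uniformly as $t\to\infty$. For $x<9$ we also have $x\to9$ and $m\to M_1$. For $x\ge9$ we have $U>0$. Along $\cH$,
\[
\frac{dR}{dt}=N(U+\Gamma),\qquad U^2=\frac{2m}R+\Gamma^2-1 .
\]

Fix $\eps>0$. Suppose that $R\ge2M_1+\eps$ at a sufficiently late point of $\cH$. Then $dR/dt$ is bounded below by a positive constant from that point on. This contradicts $R\lesssim t^{2/3}$. Hence $\limsup R\le2M_1$, so $\tau$ is bounded on $\cH$. Since $x$ increases along $\cH$, it follows that $x<9$ on $\cH$. Thus the fluid lines with $x\ge9$ avoid $\mathcal B$. They have infinite length because $N\ge1/2$ for $t\ge1$. This completes (3).

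It also follows that $d$ is bounded on $\cH$, and that $U<0$ there at late times. If $R\le2M_1-\eps$ at a sufficiently late point, then $dR/dt$ is bounded above by a negative constant from that point on. This is impossible. Therefore $R\to2M_1$ and $m\to M_1$ along $\cH$.

Let $E(N^{-1}\partial_t+b^{-1}\partial_x)$ be the affinely parametrized generator of $\cH$. The geodesic equation gives
\[
\frac{d\log E}{dt}=-\frac{\dot b}b-\frac{N'}b .
\]
Along $\cH$ the function $d$ is bounded and $\theta'\to\infty$. From $aQ=a+x\theta't_c^{-1/3}\psi(s)$ and the expansion of $\psi$ at $1$, we get $\partial_t\log(aQ)=1/(3d)+o(1)$. So by \eqref{e:main}, $E$ is eventually decreasing. The affine parameter $\int(N/E)\,dt$ therefore diverges. This completes (2).

\subsection{The singularity}
Continue the closed FLRW solution of the core beyond $t=T-1$. In terms of its proper time $\mathsf t$,
\[
\Bigl(\frac{d\mathsf a}{d\mathsf t}\Bigr)^2=\frac{8\pi}3\rho\,\mathsf a^2-\mathsf k,\qquad\frac{d\rho}{d\mathsf a}=-\frac{3(\rho+p)}{\mathsf a}.
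\]
At $t=T-1$ the scale factor is decreasing. Up to errors that are small with $\kappa$ and $1/T$, we have $\mathsf a=1$, $\frac{8\pi}3\rho\,\mathsf a^3=\frac49$ and $\mathsf k=0$ there. Since $0<p\le\rho$, the density is finite while $\mathsf a>0$, and $\rho\,\mathsf a^3$ increases as $\mathsf a$ decreases. So $\mathsf a$ reaches $0$, and $\rho\to\infty$, after a bounded proper time. The remaining conformal time is at most a quantity close to
\[
\int_0^1\frac{d\mathsf a}{\frac23\mathsf a^{1/2}}=3 .
\]

The conformal distance from $x=3$ to $x=7$ is at least $4$. So the domain of dependence of $\{t=T-1,\ x<7\}$ contains the fluid lines with $x\le3$ all the way to the crunch. The union of $\cM_0$ with this domain is again a globally hyperbolic development, so it lies in $\cM$. The crunch occurs at one finite conformal time, and so it is a spacelike boundary. It is a curvature singularity because $\mathrm{Ric}_{ab}\mathrm{Ric}^{ab}=64\pi^2(\rho^2+3p^2)$.

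As $\mathsf a\to0$,
\[
\frac d{d\mathsf t}\rho^{-1/2}=-(1+o(1))\sqrt{6\pi}\,\Bigl(1+\frac p\rho\Bigr).
\]
This gives the stated blowup rate. Finally $T_*=\int_{t_0}^{T-1}N\,dt+O(1)=(1+o(1))T$, by \eqref{e:main}. Scaling back by $L$ proves (4), and with it Theorem \ref{t:2}.\qed

\subsection{Proof of Corollary \ref{c:1}}
The solution of Theorem \ref{t:2} is exactly FLRW outside the world tube of $B'$. We may therefore replace the world tube of each $B_i'$ in the quotient spacetime by the corresponding solution. The time coordinates used for different balls agree in the FLRW region up to affine changes, because the lapse there is always $N(\bar\rho)$. The arguments of this section take place inside one tube and are unchanged. This proves (1).

For (2), choose the collapse times so large that the data lie in the given neighborhood. Being trapped is an open condition. So by \ref{A2}, all nearby solutions of the constraints also develop a trapped sphere. This sphere lifts to the universal cover, which has the noncompact Cauchy surface $\Rbb^3$. The null energy condition holds because $\rho+p>0$. By \ref{A3} the cover is future null geodesically incomplete, and hence so is the development.\qed

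\appendix
\section{Standard results}\label{s:app}

\begin{enumerate}
\renewcommand{\theenumi}{(A\arabic{enumi})}
\renewcommand{\labelenumi}{\theenumi}
\item\label{A1} \emph{Hyperbolic systems} \cite[Chapter 2]{Majda}. A symmetrizable quasilinear system with smooth coefficients has a unique local smooth solution for smooth data on a spacelike curve. Disturbances travel no faster than the extreme characteristic speeds. A solution that differs from a given smooth function only on a compact spatial set continues as long as it stays in a compact subset of the state space and its first derivatives stay bounded. Given a smooth solution on a compact time interval, every sufficiently small smooth perturbation of its data, with fixed compact support, gives a solution on the same interval. In one space dimension and for $j\ge1$, the difference in $C^j$ is bounded by a constant times the difference of the data in $C^{j+2}$.

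\item\label{A2} \emph{The Einstein--Euler Cauchy problem} \cite{CB,CBG,HE}. Smooth data that satisfy the constraints, with $\rho>0$ and $0<c\le1$, have a unique maximal globally hyperbolic development. Every globally hyperbolic development of the data embeds in it. On compact subsets, the solution depends continuously on the data.

\item\label{A3} \emph{Penrose's theorem} \cite{Penrose,HE}. A globally hyperbolic spacetime that has a noncompact Cauchy surface, satisfies the null energy condition and contains a closed trapped surface is future null geodesically incomplete.
\end{enumerate}

\end{document}
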